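\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\{0,1\}^{\N}}
\newcommand{\PI}{\boldsymbol{\Pi}^1_2}
\newcommand{\SI}{\boldsymbol{\Sigma}^1_1}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\title{Infinite linear patterns in sets of positive density\\ cannot be classified}
\author{Claude}
\date{Autonomous unpublished manuscript}

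\begin{document}
\maketitle

\begin{abstract}
We show that the countable systems of linear equations which have an injective solution in every set of positive upper Banach density form a $\PI$-complete set. The same holds for kernel and image partition regularity. Thus the criteria of Szemer\'edi and Rado for finite systems have no Borel, analytic or co-analytic counterpart for infinite ones. The proof uses quadratic Bohr sets to make linear configurations enforce arbitrary Boolean constraints.
\end{abstract}

\section{Introduction}

By a \emph{system} we mean a set of homogeneous linear equations with integer coefficients in the variables $x_1,x_2,\ldots$, each equation involving finitely many variables. A solution is \emph{injective} if its entries are pairwise distinct. We call a system
\begin{itemize}
\item \emph{density regular} if it has an injective solution in every $A\subseteq\N$ of positive upper Banach density;
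\item \emph{partition regular} if every finite coloring of $\N$ admits a monochromatic solution, injective or not.
\end{itemize}
A system satisfies the \emph{columns condition} if its variables can be split into a well-ordered family of classes so that, for each class, some rational solution equals $1$ on that class and $0$ on all later ones. For finitely many equations both kinds of regularity are completely understood.

\begin{theo}[Rado \cite{Rado}; Szemer\'edi \cite{Sz}, see also \cite{FGR}]\label{finite}
A finite system is partition regular if and only if it satisfies the columns condition. It is density regular if and only if it has an injective solution and the coefficients of each equation add up to zero.
\end{theo}

For infinite systems there are many positive results but no general criterion. On the partition side the basic example is Hindman's theorem \cite{Hi}. Finding an analogue of Rado's theorem is a long-standing problem, see \cite{HLS}, and Barber, Hindman, Leader, and Strauss \cite{BHLS} showed that the columns condition is not even necessary.

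On the density side, every set of positive upper Banach density contains sumsets $B_1+\cdots+B_k$ of infinite sets \cite{MRR,KMRR1}. After a shift, it also contains all sums of at most $k$ distinct elements of an infinite set \cite{KMRR3}. An example of Straus \cite[Theorem 11.6]{Hi79} shows that the bound $k$ is needed. Hern\'andez \cite{He} considered finitely many linear forms evaluated on all decreasing tuples from an infinite set, and put forward two conditions on the coefficients as a criterion for such patterns. The general question, which guides the survey \cite{KMRR2}, is which infinite configurations occur in every set of positive density.

We prove that, already for linear configurations, this question has no answer of a simpler form than the definition. There are countably many equations, so the systems form a Cantor space. Both kinds of regularity read ``for every set (or coloring) there is a solution'', and so they define $\PI$ subsets of this space.

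\begin{theo}\label{main}
The set of density regular systems and the set of partition regular systems are $\PI$-complete. This remains true among the systems in which every equation has at most twelve variables.
\end{theo}

In particular, these sets are neither analytic nor co-analytic. Regularity is therefore not equivalent to any Borel condition on the coefficients. Nor is it equivalent to the existence of a countable certificate subject to Borel requirements, such as an ordered partition of the columns, or to the absence of a countable obstruction of that kind.

The theorem can be restated for linear forms, which is the language of \cite{He}. A family $\Psi$ of linear forms with integer coefficients is \emph{density regular} if for every $A\subseteq\N$ of positive upper Banach density there are $t\geq0$ and natural numbers $b_1<b_2<\cdots$ with $\psi(b)+t\in A$ for all $\psi\in\Psi$. It is \emph{image partition regular} if for every finite coloring of $\N$ there is $x\in\N^\N$ such that $\{\psi(x):\psi\in\Psi\}$ is a monochromatic subset of $\N$.

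\begin{theo}[Reformulation of Theorem \ref{main} using linear forms]\label{forms}
The set of density regular families of linear forms and the set of image partition regular families are $\PI$-complete.
\end{theo}

Rado's proof shows that one countable list of colorings detects every finite system that is not partition regular. Our construction has the following purely combinatorial consequence. It shows that, for infinite systems, no list of fewer than continuum many sets or colorings suffices.

\begin{cor}\label{continuum}
There are continuum many systems, none of them density regular, such that every set of positive upper Banach density contains injective solutions of all but countably many of them. Likewise, there are continuum many systems, none of them partition regular, such that every finite coloring admits monochromatic solutions of all but countably many of them.
\end{cor}

The systems behind Theorem \ref{main} have unbounded coefficients. One might hope that a bound on the coefficients restores a simple criterion, and it was conjectured in \cite{BHLS} that the columns condition is then necessary for partition regularity. Neither is the case.

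\begin{theo}\label{bounded}
Consider the systems in which the absolute values of the coefficients of each equation add up to at most twelve.
\begin{enumerate}[(i)]
\item The density regular ones and the partition regular ones form $\SI$-hard sets. In particular, neither set is Borel.
\item Some partition regular system of this kind fails the columns condition.
\end{enumerate}
\end{theo}

We do not know the exact complexity in part (i). We also stress that our results leave room for classifications within restricted families, for instance those described by finitely many forms.

The main difficulty in Theorem \ref{main} is that the integer solutions of a system form a group, so the equations alone cannot force a quantity to take just two values. The following example shows how a coloring can.

\begin{ex}\label{example}
Fix $\eta\in\R$ and color $y\in\N$ by $\lfloor 13\{\eta y^2\}\rfloor$. Suppose that $y$, $y+a$, $y+b$, $y+a+b$ have the same color. From
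\[
(y+a+b)^2-(y+a)^2-(y+b)^2+y^2=2ab
\]
we see that $2\eta ab$ is within $2/13$ of an integer.
\end{ex}

Given two linear forms $f$ and $g$, we use linear equations to tie three such quadruples together so that $a_1b_1+a_2b_2+a_3b_3=Mfg$. Doing this for infinitely many $M$ forces $fg=0$ in every monochromatic solution, if $\eta$ is generic. The point is that the equations can be chosen so that, whenever $fg=0$, the quadruples exist in \emph{every} set of positive density. This lets a system encode the existential quantifier of a $\PI$ statement. The universal quantifier is supplied by the choice of the set.

Some of the ingredients have a history. Quadratic Bohr sets as obstructions go back to Furstenberg \cite{Fu}, and colorings adapted to lacunary sequences appear in \cite{Ka}. The idea of writing arbitrary multiples of a fixed integer as combinations of elements of a dense set, with finitely many early equations treated separately, is due to Barber, Hindman, and Leader \cite{BHL}. Coding trees by divisibility is standard in abelian group theory, see for example \cite{DM}. Complexity bounds were used to rule out classifications in \cite{FRW,TV}. The closest results we know in Ramsey theory are the undecidability theorems for polynomial equations in \cite{FJM} and a non-Borel result on sumsets in random sets in \cite{LS}. We are not aware of earlier complexity lower bounds for infinite linear systems.

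Section \ref{sec2} collects notation and standard facts. In Section \ref{sec3} we attach a system to any countable family of Boolean constraints, and we state its key property as Lemma \ref{key}. Section \ref{sec4} derives Theorems \ref{main} and \ref{forms} and Corollary \ref{continuum} from this lemma, which is proved in Section \ref{sec5}. Section \ref{sec6} contains the proof of Theorem \ref{bounded}.

\section{Preliminaries}\label{sec2}

\subsection{Notation}

We write $\N=\{1,2,\ldots\}$ and $\T=\R/\Z$. For $\xi\in\T^d$, $\norm{\xi}$ is the largest distance from a coordinate of $\xi$ to $0$. We call $A\subseteq\N$ \emph{dense} if it has positive upper Banach density. An \emph{IP set} is the set of finite sums of distinct terms of an increasing sequence in $\N$.

For a sequence $\alpha$, $\alpha|n$ is the word formed by its first $n$ terms. For a word $s$, $|s|$ is its length and $s^-$ is $s$ with the last letter removed. We order the nonempty binary words by length and then lexicographically. We let $\Sigma_s$ be the finite set of words that precede $s$ in this order and are not prefixes of $s$.

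A \emph{node} of length $n\geq1$ is a pair $\nu=(s,\sigma)\in\{0,1\}^n\times\N^n$, and for $n\ge 2$ we put $\nu^-=(s^-,\sigma^-)$. A \emph{tree of nodes} is a set $\cT$ of nodes closed under $\nu\mapsto\nu^-$. Its \emph{projection} is
\[
\pi(\cT)=\big\{\alpha\in\cC:\text{there is }\beta\in\N^\N\text{ with }(\alpha|n,\beta|n)\in\cT\text{ for all }n\big\}.
\]

\subsection{Basic notions in descriptive set theory}

We refer to \cite{Ke} for this material. The $\SI$ sets are the analytic sets. A set is $\PI$ if it has the form $\{y:\forall\alpha\,\exists\beta\ (y,\alpha,\beta)\in F\}$, where $F$ is Borel and $\alpha,\beta$ range over Polish spaces. A set is \emph{hard} for one of these classes if every subset of $\N^\N$ in the class is a continuous preimage of it. It is \emph{complete} if it also belongs to the class.

The projections $\pi(\cT)$ are exactly the analytic subsets of $\cC$. The set of trees of words over $\N$ that have an infinite branch is $\SI$-complete. Finally,
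\begin{equation}\label{complete}
\{\cT:\pi(\cT)=\cC\}\quad\text{is $\PI$-complete.}
\end{equation}
Indeed, every $\PI$ subset of $\N^\N$ can be written as above with $\alpha\in\cC$, $\beta\in\N^\N$ and $F$ closed. Send $y$ to the tree of nodes $(s,\sigma)$ such that $(y|n,s,\sigma)$, where $n=|s|$, extends to a point of $F$. This map is a continuous reduction.

\subsection{Basic notions in recurrence}

A \emph{Bohr neighborhood} is a subset of $\Z$ containing $\{n:\norm{n\theta}<\varepsilon\}$ for some $\theta\in\T^d$ and $\varepsilon>0$. Bohr neighborhoods are closed under finite intersections. If $V$ is one and $k\neq0$, then so are $kV$ and $\{n:kn\in V\}$.

Let $A$ be dense. Furstenberg's correspondence principle \cite{Fu} gives an invertible probability preserving system $(X,\mu,T)$ and a set $E$ with $\mu(E)>0$ such that, for every finite $F\subseteq\Z$,
\begin{equation}\label{corr}
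\mu\Big(\bigcap_{n\in F}T^{-n}E\Big)>0\quad\Longrightarrow\quad y+F\subseteq A\text{ for infinitely many }y.
\end{equation}
We fix such a system for each $A$ and put
\[
D=D(A)=\{n\in\Z:\mu(E\cap T^{-n}E)>0\}.
\]

\begin{lemma}\label{pigeon}
Among any $R>1/\mu(E)$ distinct integers, some two differ by an element of $D$. Every Bohr neighborhood contains a positive element of $D$. If $A$ contains an IP set, this element can be taken in $A$.
\end{lemma}

\begin{proof}
The first claim is the pigeonhole principle. For the others, take the partial sums of an increasing sequence, chosen to generate an IP set inside $A$ if there is one. Pass to a subsequence of the partial sums whose differences all lie in the given neighborhood, and apply the first claim.
\end{proof}

\begin{prop}[F\o lner \cite{Fo}]\label{folner}
There are $m\in\N$, $\varepsilon\in(0,1/2)$ and $\theta\in\T^d$, with $\Z\theta$ dense in $\T^d$, such that the Bohr neighborhood
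\[
V=\{mn:\norm{n\theta}<\varepsilon\}
\]
is contained in $D$ up to a set of zero upper Banach density in $\Z$.
\end{prop}

\begin{proof}
By the theorems of Herglotz and Wiener, $\mu(E\cap T^{-n}E)=\phi(n)+\psi(n)$, where $\phi$ is real and almost periodic, $\phi(0)>0$, and $\psi$ tends to $0$ in uniform density. So the Bohr neighborhood $\{\phi>\phi(0)/2\}$ lies in $D$ up to a set of zero upper Banach density. It contains a set of the stated form, as one sees by passing to the identity component of the closed subgroup generated by its frequency vector.
\end{proof}

\section{The system of a program}\label{sec3}

A \emph{program} $\cP$ consists of countably many unknowns with values in $\{0,1\}$, countably many constraints of the forms
\begin{enumerate}[(a)]
\item $z=1$,
\item $z=z'+z''$,
\item only finitely many terms of a given sequence of unknowns $(z_k)_{k\in\N}$ equal $1$,
\end{enumerate}
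and countably many \emph{tests}. A test is a pair $(z,\lambda)$, where $z$ is an unknown and $\lambda\in\Z\setminus\{0\}$. A \emph{solution} of $\cP$ is an assignment of values that satisfies the constraints. A test $(z,\lambda)$ is \emph{active} in a solution if $z=1$.

\begin{remark}\label{express}
With auxiliary unknowns, two further kinds of constraint can be expressed. The inequality $z'\leq z$ is $z=z'+z''$ for a new unknown $z''$. To say that at least one of $z_1,z_2,\ldots$ equals $1$, introduce new unknowns $r_0,r_1,\ldots$ and $z_k'\leq z_k$. Then require that $r_0=1$, that $r_{k-1}=r_k+z_k'$ for all $k\geq1$, and that only finitely many $r_k$ equal $1$.
\end{remark}

We build a system from two kinds of pieces. Each piece has its own variables, which no earlier piece uses.

A \emph{register} with parameter $P\geq1$ is the linear form $(x-x')+P(x''-x''')$ in four new variables.

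For $P\geq2$ put
\[
p=(1,P,P^2),\qquad q=(P,P^3-1,-P^2),\qquad c=p\times q,\qquad M_P=c\cdot c .
\]
Since $p\cdot q=0$, the vectors $p,q,c$ form an orthogonal basis of $\R^3$, and $M_P=(p\cdot p)(q\cdot q)$ increases with $P$. Let $f$ and $g$ be linear forms. A \emph{block} with parameter $P$ for the pair $(f,g)$ has twelve new variables $y_i^{00},y_i^{10},y_i^{01},y_i^{11}$, where $i=1,2,3$. Writing $a_i=y_i^{10}-y_i^{00}$ and $b_i=y_i^{01}-y_i^{00}$, its equations are
\begin{equation}\label{block}
\begin{gathered}
y_i^{11}-y_i^{10}-y_i^{01}+y_i^{00}=0\quad(i=1,2,3),\\
a\cdot q=0,\qquad a\cdot c=M_Pf,\qquad b\cdot p=0,\qquad b\cdot c=M_Pg.
\end{gathered}
\end{equation}
The second line says that $a\in fc+\R p$ and $b\in gc+\R q$. Hence it implies
\begin{equation}\label{product}
a\cdot b=M_Pfg.
\end{equation}

We now define the system $\cS(\cP)$. Reserve the variables $x_1,\ldots,x_6$ and put
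\[
u=x_2-x_1,\qquad v=x_4-x_3.
\]
The variables $x_5$ and $x_6$ will occur in no equation of $\cS(\cP)$. Introduce a register $[z]$ for each unknown $z$, registers $W_1,W_2,\ldots$ for each constraint of type (c), and two new variables $y,y'$ for each test. For the constraints of types (a), (b) and (c), include respectively the equations
\begin{equation}\label{linear}
[z]=v,\qquad [z]=[z']+[z''],\qquad W_k=[z_k]+(k+1)W_{k+1}\quad(k\in\N).
\end{equation}
Finally, include infinitely many blocks for each of the pairs
\begin{equation}\label{pairs}
\begin{aligned}
&\big([z],\,v-[z]\big)&&\text{for each unknown }z,\\
&\big([z],\,\lambda u-(y-y')\big)&&\text{for each test }(z,\lambda).
\end{aligned}
\end{equation}
There are countably many registers and blocks, and we give them pairwise distinct parameters $P\geq2$. Every equation has at most twelve variables, and its coefficients add up to zero.

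The next lemma is the main technical result of the paper.

\begin{lemma}\label{key}
Let $\cP$ be a program.
\begin{enumerate}[(i)]
\item There is a $13$-coloring of $\N$ with the following property. For every monochromatic solution of $\cS(\cP)$ with $v\neq0$, the values $z=[z]/v$ form a solution of $\cP$, and $y-y'=\lambda u$ for every active test $(z,\lambda)$.
\item For every dense set $A$ there is a Bohr neighborhood $U$ with the following property. Let $u\in U\cap D$ be positive, and take a solution of $\cP$ such that $\lambda u\in D$ for every active test $(z,\lambda)$. Then there is a Bohr neighborhood $U'$ such that, for every positive $v\in U'\cap D$, the system $\cS(\cP)$ has an injective solution in $A$ with these values of $u$ and $v$, and with $[z]=vz$ for every unknown $z$.
\end{enumerate}
\end{lemma}

\section{The main result}\label{sec4}

Enumerate the pairs $(j,s)$, where $j\in\N$ and $s$ is a nonempty binary word. Choose $\lambda_{j,s}\in\N$ so that, in this enumeration, each number $j\lambda_{j,s}$ is at least seven times the previous one.

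Let $\cP$ be the following program. For each $j\in\N$ it has an unknown $z_{j,\nu}$ for every node $\nu$, and an unknown $e_{j,s,s'}$ for every nonempty binary word $s$ and every $s'\in\Sigma_s$. It also has the auxiliary unknowns of Remark \ref{express}. For each $j$, the constraints are:
\begin{enumerate}[(P1)]
\item $z_{j,\nu}\leq z_{j,\nu^-}$ for every node $\nu$ of length at least $2$;
\item for every $n$, only finitely many nodes $\nu$ of length $n$ have $z_{j,\nu}=1$;
\item for every $s$, either $e_{j,s,s'}=1$ for some $s'\in\Sigma_s$, or $z_{j,(s,\sigma)}=1$ for some $\sigma\in\N^{|s|}$.
\end{enumerate}
The tests are the pairs $(e_{j,s,s'},\,\lambda_{j,s}-\lambda_{j,s'})$.

For a tree of nodes $\cT$ define
\[
\cS_\cT=\cS(\cP)\cup\big\{[z_{j,\nu}]=0: j\in\N,\ \nu\notin\cT\big\},\qquad
\cS_\cT^+=\cS_\cT\cup\{u=x_5,\ v=x_6\}.
\]
Both systems depend continuously on $\cT$. Every solution of $\cS_\cT^+$ in $\N$ has $u,v>0$, and every injective solution of $\cS_\cT$ has $uv\neq0$.

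\begin{theo}\label{duality}
\leavevmode
\begin{enumerate}[(i)]
\item For every $\alpha\in\cC$ there is a $39$-coloring of $\N$ such that, whenever $\alpha\notin\pi(\cT)$, the system $\cS_\cT$ has no monochromatic solution with $uv\neq0$.
\item For every dense set $A$ there is a countable set $O\subseteq\cC$ such that, whenever $O\subseteq\pi(\cT)$, the system $\cS_\cT$ has an injective solution in $A$ with $u,v>0$.
\item For every finite coloring of $\N$ there is a countable set $O\subseteq\cC$ such that, whenever $O\subseteq\pi(\cT)$, the system $\cS_\cT^+$ has a monochromatic solution.
\end{enumerate}
\end{theo}

\begin{proof}
(i) We first find $\xi\in\R$ such that, for all $j$ and $s$,
\begin{equation}\label{interp}
\begin{aligned}
\norm{j\lambda_{j,s}\xi-\tfrac12}&\leq\tfrac1{12}&&\text{if $s$ is a prefix of $\alpha$},\\
\norm{j\lambda_{j,s}\xi}&\leq\tfrac1{12}&&\text{otherwise}.
\end{aligned}
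\end{equation}
For $N=j\lambda_{j,s}$, the condition holds on a family of closed intervals of length $1/(6N)$ whose centers are $1/N$ apart. Every closed interval of length at least $7/(6N)$ contains one of them. By the growth of the numbers $j\lambda_{j,s}$ we can choose these intervals nested, which gives $\xi$.

Color $x\in\N$ by $\lfloor3\{\xi x\}\rfloor$ together with its color from Lemma \ref{key}(i). Suppose that $\cS_\cT$ has a monochromatic solution with $uv\neq0$. We show that $\alpha\in\pi(\cT)$. By Lemma \ref{key}(i) we obtain a solution of $\cP$, and in it $z_{j,\nu}=0$ for all $j$ and all $\nu\notin\cT$. From now on let $j=|u|$.

Let $s$ be a prefix of $\alpha$ and let $s'\in\Sigma_s$. Then $s'$ is not a prefix of $\alpha$. If $e_{j,s,s'}=1$, the two variables of the corresponding test satisfy $y-y'=\pm j(\lambda_{j,s}-\lambda_{j,s'})$. By \eqref{interp} this gives $\norm{\xi(y-y')}\geq1/3$, which is impossible because $y$ and $y'$ have the same color. So (P3) yields $\sigma$ with $z_{j,(s,\sigma)}=1$.

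The nonempty words $\sigma$ with $z_{j,(\alpha|n,\sigma)}=1$, where $n=|\sigma|$, therefore include words of every length. They are closed under taking nonempty prefixes by (P1), and there are finitely many of each length by (P2). K\"onig's lemma gives $\beta\in\N^\N$ with $z_{j,(\alpha|n,\beta|n)}=1$ for all $n$. All these nodes lie in $\cT$, so $\alpha\in\pi(\cT)$.

\smallskip
(ii) Let $U$ be given by Lemma \ref{key}(ii), and use Lemma \ref{pigeon} to pick a positive $u\in U\cap D$. For each $j$, call a word $s$ \emph{$j$-exceptional} if
\[
(\lambda_{j,s}-\lambda_{j,s'})u\notin D\qquad\text{for all }s'\in\Sigma_s.
\]
Consider a set of $j$-exceptional words, none of which is a prefix of another. For any two of them, one belongs to the set $\Sigma_s$ of the other. As $D=-D$, no two of the corresponding integers $\lambda_{j,s}u$ differ by an element of $D$. By Lemma \ref{pigeon}, the set has at most $1/\mu(E)$ elements.

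Take such a set $F$ of the largest possible size. Every $j$-exceptional word is a prefix or an extension of a member of $F$. The $j$-exceptional extensions of a given member form a chain, since otherwise $F$ could be enlarged. Hence there is a finite set $O_j\subseteq\cC$ such that every $j$-exceptional word is a prefix of an element of $O_j$. Put $O=\bigcup_jO_j$.

Suppose that $O\subseteq\pi(\cT)$. For $\alpha\in O$ choose $\beta_\alpha\in\N^\N$ with $(\alpha|n,\beta_\alpha|n)\in\cT$ for all $n$. Set $z_{j,\nu}=1$ exactly when $\nu=(\alpha|n,\beta_\alpha|n)$ for some $\alpha\in O_j$ and some $n$. Set $e_{j,s,s'}=1$ exactly when $(\lambda_{j,s}-\lambda_{j,s'})u\in D$.

Then (P1)--(P3) hold, every active test $(z,\lambda)$ has $\lambda u\in D$, and $z_{j,\nu}=0$ for $\nu\notin\cT$. Let $U'$ be given by Lemma \ref{key}(ii), and pick a positive $v\in U'\cap D$. The resulting injective solution of $\cS(\cP)$ in $A$ has $[z_{j,\nu}]=vz_{j,\nu}$, so it solves $\cS_\cT$.

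\smallskip
(iii) The union of the color classes that are not dense has zero upper Banach density. Its complement contains arbitrarily long intervals, and hence an IP set. By Hindman's theorem, applied inside this IP set, some dense color class $A$ contains an IP set. Repeat the proof of (ii) for $A$, using Lemma \ref{pigeon} to choose $u$ and $v$ in $A$. Then replace the values of $x_5$ and $x_6$ by $u$ and $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\pi(\cT)=\cC$, then $\cS_\cT$ is density regular and $\cS_\cT^+$ is partition regular, by parts (ii) and (iii) of Theorem \ref{duality}. Otherwise, apply part (i) to some $\alpha\notin\pi(\cT)$. The resulting coloring admits no monochromatic solution of $\cS_\cT^+$ and no injective monochromatic solution of $\cS_\cT$, and one of its classes is dense. So both sets are $\PI$-hard by \eqref{complete}, and they are $\PI$ by definition.
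\end{proof}

\begin{remark}
The same reduction applies to every notion between density regularity and the existence of injective monochromatic solutions for all $39$-colorings. For example, it applies to injective partition regularity and to regularity for sets of positive upper density.
\end{remark}

\begin{proof}[Proof of Theorem \ref{forms}]
Both sets are $\PI$ by definition. Let $\Psi_\cT$ consist of the forms $x_i$ for $i\in\N$, together with the forms $x_1+n\ell(x)$, where $n\in\Z$ and $\ell(x)=0$ is an equation of $\cS_\cT^+$. This family depends continuously on $\cT$. The values $x_1+n\ell(x)$, $n\in\Z$, are bounded below only if $\ell(x)=0$. Hence $\Psi_\cT$ is image partition regular if and only if $\cS_\cT^+$ is partition regular.

Next, remove the forms $x_5$ and $x_6$ from $\Psi_\cT$, and substitute $x_i=b_i-b_{i-1}$ with $b_0=0$. Increasing sequences $b$ correspond to arbitrary $x\in\N^\N$. Suppose that all the remaining forms take values in $A-t$. Then $x$ solves $\cS_\cT^+$, so $u,v>0$. Since $\cS_\cT$ is translation invariant, the numbers $x_i+t$ with $i\neq5,6$ give a solution of $\cS_\cT$ in $A$ with the same $u$ and $v$. Conversely, a solution of $\cS_\cT$ in $A$ with $u,v>0$ gives such a pattern with $t=0$, on setting $x_5=u$ and $x_6=v$. By Theorem \ref{duality}, the new family is density regular if and only if $\pi(\cT)=\cC$.
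\end{proof}

\begin{proof}[Proof of Corollary \ref{continuum}]
For each $\alpha\in\cC$ choose a tree $\cT_\alpha$ with projection $\cC\setminus\{\alpha\}$. Apply Theorem \ref{duality} to the systems $\cS_{\cT_\alpha}$ and $\cS_{\cT_\alpha}^+$, noting that $O\subseteq\pi(\cT_\alpha)$ whenever $\alpha\notin O$.
\end{proof}

\section{Proving Lemma \ref{key}}\label{sec5}

We start with the part that concerns colorings.

\begin{proof}[Proof of Lemma \ref{key}(i)]
Fix a pair from \eqref{pairs} and an integer $N\neq0$. Consider the set of $\eta\in\R$ such that $\norm{2\eta M_PN}>6/13$ for the parameter $P$ of some block of this pair. It is open, and it is dense in $\R$ because the numbers $M_P$ involved are unbounded. By Baire's theorem, some $\eta$ lies in all of these countably many sets. Color $y$ by $\lfloor13\{\eta y^2\}\rfloor$.

Take a monochromatic solution with $v\neq0$. By Example \ref{example} and \eqref{product}, every block for a pair $(f,g)$ satisfies
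\[
\norm{2\eta M_Pfg}\leq\sum_{i=1}^3\norm{2\eta a_ib_i}<\frac6{13}.
\]
By the choice of $\eta$, this forces $fg=0$ for every pair in \eqref{pairs}. Thus $[z]\in\{0,v\}$ for every unknown $z$, and $y-y'=\lambda u$ for every test $(z,\lambda)$ with $[z]=v$.

The constraints of types (a) and (b) follow at once from \eqref{linear}. For a constraint of type (c), \eqref{linear} gives
\[
|W_{k+1}|\leq\frac{|W_k|+|v|}{k+1}.
\]
So the integers $W_k$ are bounded by $\max(|W_1|,|v|)$, and by the same inequality they tend to $0$. Hence $W_k=0$, and therefore $[z_k]=0$, for all large $k$.
\end{proof}

For the rest of this section fix a dense set $A$, and let $m,\varepsilon,\theta$ and $V$ be as in Proposition \ref{folner}. Say that a vector $p\in\Z^r$ is \emph{$H$-free} if $k\cdot p\neq0$ for every nonzero $k\in\Z^r$ with $\max_i|k_i|<H$. The vectors
\[
(P,-1),\qquad(1,P,P^2),\qquad(P,P^3-1,-P^2)
\]
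are $P$-free, as one sees by reducing a relation modulo $P$, once for the first vector and twice for the others.

\begin{lemma}\label{lines}
There is $H\in\N$ with the following property. Let $r\in\{2,3\}$, let $p\in\Z^r$ have nonzero entries, and let $a\in\Z^r$. Suppose either that $a\in V^r$, or that $a\in(m\Z)^r$ and $p$ is $H$-free. Then $a+wp\in D^r$ for infinitely many $w\in\Z$.
\end{lemma}

\begin{proof}
Consider the subgroup $G_p=\{(p_1\xi,\ldots,p_r\xi):\xi\in\T^d\}$ of $(\T^d)^r$. A character $(k_1,\ldots,k_r)\in(\Z^d)^r$ is trivial on $G_p$ only if $\sum_ip_ik_i=0$. So each fixed nontrivial character is nontrivial on $G_p$ once $p$ is $H$-free with $H$ large. Consequently the Haar measure of $G_p$ tends weakly to that of $(\T^d)^r$ as $H\to\infty$, uniformly over $H$-free $p$. Choose $H$ so that $G_p$ meets every open ball of radius $\varepsilon$ whenever $p$ is $H$-free.

Write $a=ma'$. The open set
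\[
\Omega=\big\{\xi\in\T^d:\norm{a_i'\theta+p_i\xi}<\varepsilon\text{ for }i=1,\ldots,r\big\}
\]
is nonempty: in the first case it contains $0$, and in the second this follows from the choice of $H$. Since $\Z\theta$ is dense, the set of $w'\in\Z$ with $w'\theta\in\Omega$ has bounded gaps. For each such $w'$ we have $a+mw'p\in V^r$. As $p_i\neq0$, the set of $w'$ with $a_i+mw'p_i\in V\setminus D$ has zero upper Banach density. Removing these $r$ sets leaves infinitely many $w'$.
\end{proof}

Fix $H$ as in the lemma. We say that a piece can be \emph{filled} if its new variables can be given pairwise distinct values in $A$, all larger than any prescribed bound.

\begin{lemma}\label{fillreg}
Suppose that $N\in V$, or that $N\in m\Z$ and $P\geq H$. Then a register with parameter $P$ can be filled so that its value is $N$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lines} to $a=(N,0)$ and the vector $(P,-1)$. Taking $|w|$ large, we obtain nonzero $n_1,n_2\in D$ with $n_1+Pn_2=N$. By \eqref{corr}, each $n_i$ is the difference of two arbitrarily large elements of $A$.
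\end{proof}

\begin{lemma}\label{fillblock}
Consider a block with parameter $P$. Suppose that one of its forms $f,g$ has the value $0$ and the other has the value $N$. If $Nc\in V^3$, or if $N\in m\Z$ and $P\geq H$, then the block can be filled so that \eqref{block} holds.
\end{lemma}

\begin{proof}
Both $p$ and $q$ are $P$-free and have nonzero entries, so the two cases are symmetric. Assume that $f=N$ and $g=0$. By Lemma \ref{lines} there is $w\in\Z$ such that the entries of $a=Nc+wp$ are nonzero and lie in $D$. The sets $E_i=E\cap T^{-a_i}E$ then have positive measure.

Apply the Poincar\'e recurrence theorem to the transformation $T^{q_1}\times T^{q_2}\times T^{q_3}$ and the set $E_1\times E_2\times E_3$. It gives arbitrarily large $w'$ such that $b=w'q$ satisfies
\[
\mu(E_i\cap T^{-b_i}E_i)>0\qquad(i=1,2,3).
\]
Take $w'$ so large that $|b_i|>|a_i|$ for each $i$. By \eqref{corr}, for each $i$ there are arbitrarily large $y$ such that the four distinct numbers $y$, $y+a_i$, $y+b_i$, $y+a_i+b_i$ lie in $A$. Choose three such quadruples far apart. They satisfy \eqref{block}, because $a\in fc+\R p$ and $b\in\R q$.
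\end{proof}

\begin{proof}[Proof of Lemma \ref{key}(ii)]
Call a register or block \emph{small} if its parameter is less than $H$. The parameters are distinct, so there are only finitely many small pieces. Choose a Bohr neighborhood $V'\subseteq V$ such that $Nc\in V^3$ for every $N\in V'-V'$ and the vector $c$ of every small block. Note that $V'\subseteq m\Z$ and $V'\subseteq V'-V'$. Define
\[
U=\big\{u\in V':\lambda u\in V'\text{ for every test $(z,\lambda)$ whose pair has a small block}\big\}.
\]
This is a Bohr neighborhood.

Let $u$ and the solution of $\cP$ be as in the statement. We attach an integer \emph{multiplier} to every register. The multiplier of $[z]$ is $z$. For a constraint of type (c), the multiplier of $W_k$ is the finite sum
\[
w_k=\sum_{l\geq k}\frac{l!}{k!}\,z_l,
\]
which satisfies $w_k=z_k+(k+1)w_{k+1}$. Let $U'$ be the set of $v\in V'$ such that $vw\in V$ for the multiplier $w$ of every small register. This is again a Bohr neighborhood. Fix a positive $v\in U'\cap D$, and use Lemma \ref{pigeon} to fix a positive $n_0\in V'\cap D$.

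We prescribe the following values. Each register gets $v$ times its multiplier, so that \eqref{linear} holds. For a test $(z,\lambda)$, the difference $y-y'$ is $\lambda u$ if the test is active, and $n_0$ otherwise.

With these values, every pair in \eqref{pairs} has one entry equal to $0$. The other entry is $v$, except for the pair of an inactive test, where it is $\lambda u-n_0$. In all cases this entry lies in $m\Z$. If the pair has a small block, it lies in $V'-V'$. So Lemma \ref{fillblock} applies to every block, and Lemma \ref{fillreg} applies to every register.

The prescribed differences $x_2-x_1$, $x_4-x_3$ and $y-y'$ are nonzero elements of $D$. By \eqref{corr}, each is realized by arbitrarily large elements of $A$. The variables $x_5$ and $x_6$ are unconstrained. List all these pairs of variables, the registers and the blocks in one sequence. Fill them in turn, each time using elements of $A$ larger than all those used before. The result is the required injective solution.
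\end{proof}

\section{Systems with bounded coefficients}\label{sec6}

In this section all registers have parameter $1$. By Lemma \ref{fillreg}, such a register can be filled with any value in the Bohr neighborhood $V$ attached to a dense set.

\begin{proof}[Proof of Theorem \ref{bounded}(i)]
Let $\cU$ be a tree of words over $\N$. Let $\cU'$ be the tree of words that are coordinatewise at least some word of $\cU$ of the same length. It depends continuously on $\cU$. By K\"onig's lemma, $\cU'$ has an infinite branch if and only if $\cU$ does.

Assign distinct primes $p_\tau$ to the nonempty words $\tau$ over $\N$. Introduce a register $G_\sigma$ for every word $\sigma$, and registers $K_{\tau,1},\ldots,K_{\tau,p_\tau}$ for every nonempty word $\tau$. Take the equations
\begin{gather*}
G_\emptyset=x_2-x_1,\qquad G_\sigma=0\quad(\sigma\notin\cU'),\\
G_{\tau^-}=G_\tau+K_{\tau,p_\tau},\qquad K_{\tau,i+1}=K_{\tau,i}+K_{\tau,1}\quad(1\leq i<p_\tau).
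\end{gather*}
For partition regularity add the equation $x_2-x_1=x_3$. The system depends continuously on $\cU$. We show that it is regular if and only if $\cU$ has an infinite branch.

Every integer solution has $G_{\tau^-}\equiv G_\tau\pmod{p_\tau}$. A nonzero integer has finitely many prime factors, so if $G_\sigma\neq0$ then $G_\tau\neq0$ for some child $\tau$ of $\sigma$. Hence a solution with $x_1\neq x_2$ produces an infinite branch of $\cU'$, and so of $\cU$.

Conversely, let $\beta$ be an infinite branch of $\cU$. Let $A$ be dense, with $m,\varepsilon,\theta$ as in Proposition \ref{folner}. Call a word $\sigma$ \emph{live} if it is coordinatewise at least the prefix of $\beta$ of the same length, and \emph{dead} otherwise. Live words lie in $\cU'$, children of dead words are dead, and a live word $\sigma$ has finitely many dead children. Let $Q_\sigma$ be the product of the primes $p_\tau$ over these children.

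We construct integers $g_\sigma$ and $h_\tau$ such that
\begin{equation}\label{gh}
g_{\tau^-}=g_\tau+p_\tau h_\tau,\qquad\norm{ih_\tau\theta}<\varepsilon\quad(1\leq i\leq p_\tau).
\end{equation}
For dead $\sigma$ we take $g_\sigma=0$. For live $\sigma$ we take $g_\sigma=Q_\sigma y_\sigma$, where $y_\sigma$ is an integer with $\norm{y_\sigma\theta}<\varepsilon/Q_\sigma$.

By Lemma \ref{pigeon} we can choose $y_\emptyset$ so that $mg_\emptyset$ is a positive element of $D$, and lies in $A$ if $A$ contains an IP set. Suppose that $g_\sigma$ has been chosen, and let $\tau$ be a child of $\sigma$. If $\tau$ is dead, then $h_\tau=g_\sigma/p_\tau$ satisfies \eqref{gh}.

If $\tau$ is live, then $Q_\tau$ and $p_\tau$ are coprime. So as $(y,h)$ runs over the integer solutions of $Q_\tau y+p_\tau h=g_\sigma$, the points $(y\theta,h\theta)$ are dense in
\[
\{(\phi,\phi')\in\T^d\times\T^d:Q_\tau\phi+p_\tau\phi'=g_\sigma\theta\}.
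\]
This set contains $(0,\gamma/p_\tau)$, where $\gamma\in(-\varepsilon,\varepsilon)^d$ is a lift of $g_\sigma\theta$. The conditions $\norm{\phi}<\varepsilon/Q_\tau$ and $\norm{i\phi'}<\varepsilon$ for $i\leq p_\tau$ are open and hold at that point. So suitable $y_\tau$ and $h_\tau$ exist.

The values $G_\sigma=mg_\sigma$ and $K_{\tau,i}=mih_\tau$ lie in $V$ and satisfy the equations. Filling the registers one after another gives an injective solution in $A$. For partition regularity, take for $A$ a dense color class containing an IP set, as in the proof of Theorem \ref{duality}(iii), and put $x_3=mg_\emptyset$.
\end{proof}

For the second part we rewrite, with registers, a system of the kind used in \cite{BHLS}. We need some standard facts about a minimal idempotent ultrafilter $\mathfrak p$ on $\N$, see \cite{HS} and \cite[Theorem 8.22]{Fu}. Its members are dense and contain solutions of every finite system satisfying the columns condition. It contains the positive part of every Bohr neighborhood. If $B\in\mathfrak p$, then $B^\star=\{x\in B:B-x\in\mathfrak p\}$ belongs to $\mathfrak p$, and so does $B^\star-x$ for every $x\in B^\star$.

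\begin{proof}[Proof of Theorem \ref{bounded}(ii)]
Split $\{2,3,\ldots\}$ into consecutive intervals $J_1,J_2,\ldots$ with $|J_n|=2^{n+1}-2$, so that $\min J_n>n$. Consider the equations
\begin{equation}\label{long}
y_n=2x_n+\sum_{l\in J_n}x_l\qquad(n\in\N).
\end{equation}
Replace each of them by a chain of registers holding its partial sums. The first register equals $2x_n$, each later one equals the previous one plus the next $x_l$, and the last equals $y_n$. In each new equation the absolute values of the coefficients add up to at most nine.

Suppose that the new system satisfies the columns condition. Take the first class that contains some $x_l$ or some $y_n$. The corresponding rational solution satisfies \eqref{long}, and its values on these variables lie in $\{0,1\}$ and are not all zero. But \eqref{long} then forces every $x_n$, and hence every $y_n$, to vanish. This is a contradiction.

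Now fix a finite coloring. For each power of two $k$, some color class $C$ has $\{x:kx\in C\}\in\mathfrak p$. By the pigeonhole principle there are a class $C$, a power of two $k$, and $i=2^e\geq2$ such that
\[
B=\{x:kx\in C\text{ and }ikx\in C\}\in\mathfrak p.
\]
The class $C$ is dense, and we let $V$ be its Bohr neighborhood from Proposition \ref{folner}. Choose Bohr neighborhoods $V_1\supseteq V_2\supseteq\cdots$ such that $k(V_1+V_1)\subseteq V$, and such that every sum of at most $t$ elements of $V_t$ lies in $V_1$. We solve \eqref{long} with every $x_l\in B^\star\cap V_i$ and every $ky_n\in C$.

The equations with $n<e$ satisfy the columns condition. To see this, take the classes $\{y_n,x_{\max J_n}\}$ for $n=e-1,\ldots,1$, followed by all remaining variables. So these equations have a solution in $B^\star\cap V_i$. If $e=1$, we simply pick $x_1$ in this set.

For $n\geq e$, the value $x_n$ has already been chosen. Put $r=2^{n+1}/i-1$. Choose $t_1,\ldots,t_r\in B^\star\cap V_{2^{n+1}}$ one at a time, keeping all the sums $x_n+t_1+\cdots+t_j$ in $B^\star$. Among the variables $x_l$ with $l\in J_n$, give $i-2$ the value $x_n$, and give $i$ the value $t_j$ for each $j\leq r$. Then $y_n=i(x_n+t_1+\cdots+t_r)$, so $ky_n\in C$.

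Every partial sum in \eqref{long} lies in $V_1+V_1$. After multiplying by $k$, all the $x_l$ and $y_n$ lie in $C$ and all the partial sums lie in $V$. Lemma \ref{fillreg} fills the registers with elements of $C$, which gives a monochromatic solution.
\end{proof}

\end{document}
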